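# The phase transition of Φ⁴₃ is sharp and continuous

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every coupling constant, the continuum Φ⁴₃ theory has a single critical mass parameter. Above it, correlations decay exponentially. Below it, the symmetry is spontaneously broken. At the critical point the spontaneous magnetisation vanishes, with a power-law bound. The periodic lattice approximations converge throughout the symmetric phase and at the critical point, however the two cutoffs are removed. The main tool is a magnetisation inequality that is uniform in the lattice spacing. The method also applies to two-component spins, and shows that the phase transition of the XY model on ℤ^d is continuous for every d ≥ 3.

## 1. Introduction

Let $\mathbb T=(\varepsilon\mathbb Z/L\mathbb Z)^d$, where $\varepsilon\le1\le L$ and $L/\varepsilon\ge4$ is even. Write $\int=\varepsilon^d\sum$ and $\delta=\varepsilon^{-d}1_{\{0\}}$. Let $\Delta$ be the lattice Laplacian and $|x|$ the sup-norm distance to $0$. For $\lambda>0$ and $h\ge0$, consider the probability measure on fields $\varphi:\mathbb T\to\mathbb R^n$ with density proportional to
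$$\exp\Big(-\int\Big[\tfrac12|\nabla\varphi|^2+\tfrac\lambda4|\varphi|^4+\tfrac r2|\varphi|^2-h\varphi^1\Big]\Big).\tag{1}$$
Its magnetisation is $M=\langle\varphi^1_0\rangle$. The following quantities always refer to $h=0$:
$$g(x)=\langle\varphi_0^1\varphi_x^1\rangle,\qquad \chi=\int g,\qquad b=\chi/L^d .$$
Thus $b$ measures long-range order.

The Φ⁴₃ model is the case $d=3$, $n=1$, $r=\mu+a_\varepsilon$, where
$$a_\varepsilon=-3\lambda C_1(0)+6\lambda^2\int C_1^3,\qquad C_1=(1-\Delta)^{-1}\text{ on }\varepsilon\mathbb Z^3 .$$
Let $\nu_{\varepsilon,L,\mu}$ be its law at $h=0$ on $\mathcal S'(\mathbb R^3)$, with fields extended to be periodic and piecewise constant. For this model $\varepsilon\le1/4$ and $L$ are powers of two. An unadorned limit is the **joint** limit $\varepsilon\to0$, $L\to\infty$, with no relation imposed between them.

### Previous results

Finite volume is well understood, from Glimm and Jaffe [GJ] to the Girsanov construction of Barashkov and Gubinelli [BG]. The best results I know in infinite volume are the following.

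- Subsequential limits exist for all parameters and are reflection positive and non-Gaussian [GH].
- For large $\mu$ there is a unique limit with a mass gap [FO, MS, DHYZ]. The authors of [DHYZ] note that their method does not reach the transition.
- For very negative $\mu$ the symmetry is broken [FSS, CGW].
- A log-Sobolev inequality holds whenever $\chi$ is bounded [BD].
- The mass decreases continuously to zero at the end of the massive phase, and the state reached from that side has no long-range order [MR].

These results exclude neither an intermediate phase nor ordered states coexisting with the symmetric one at the critical point.

At fixed lattice spacing and for $n=1$, sharpness is due to Aizenman, Barsky and Fernández [ABF]. Continuity was proved with random currents in [ADS] for the Ising model and in [GPPS] for lattice $\varphi^4$. These continuity proofs are qualitative and give no control as $\varepsilon\to0$. A recent preprint [P] announces polynomial one-arm decay for the critical Ising model on $\mathbb Z^3$. For the XY model, continuity is listed as open in every dimension $d\ge3$ in [DL].

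### New results

**Theorem 1.** For every $\lambda>0$ there is $\mu_c\in\mathbb R$ such that the Φ⁴₃ model has the following properties.

**(a)** For $\mu>\mu_c$, $\nu_{\varepsilon,L,\mu}$ converges to a measure $\nu_\mu$ with exponentially decaying correlations. The limit $\chi(\mu)=\lim\chi$ satisfies $(\mu-\mu_c)^{-1}\le\chi(\mu)<\infty$, and $\limsup M(\mu,h)\le\chi(\mu)h$.

**(b)** $\nu_{\varepsilon,L,\mu_c}$ converges to $\nu_{\mu_c}=\lim_{\mu\downarrow\mu_c}\nu_\mu$. This measure is mixing, and its two-point function is not integrable.

**(c)** For $\mu\le\mu_c$ and $h>0$,
$$\liminf M(\mu,h)\ge\max\Big\{\tfrac23\Big(\frac{\mu_c-\mu}{\lambda}\Big)^{1/2},\Big(\frac{2h}{3\lambda}\Big)^{1/3}\Big\}.$$
There is an absolute constant $\theta>0$ such that, when $\mu_c-\mu+h$ is small,
$$\limsup M(\mu,h)\le C_\lambda(\mu_c-\mu+h)^\theta .$$

**(d)** For every $\mu<\mu_c$ there is long-range order: $\liminf b>0$. The lattice critical points $\mu_c(\varepsilon)=\inf\{\mu:\sup_L\chi<\infty\}$ converge to $\mu_c$.

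The lower bounds in (c) adapt [ABF]. The main new ingredient is the next inequality.

**Theorem 2.** Let $n\in\{1,2\}$, and let either $d=3$, or $d>3$ and $\varepsilon=1$. Let $\bar g$ be the function $g$ with $r$ replaced by $r+A$, for some $A\ge1$. Suppose $\int e^{\alpha|x|}\bar g\le K$ with $\alpha>0$. Then
$$\min(M,1)\le C(h+b)^\theta ,$$
where $\theta=\theta(d)>0$ and $C=C(d,\lambda,A,\alpha,K)$. In particular, $C$ does not otherwise depend on $\varepsilon$, $L$ or $r$.

On $\mathbb Z^d$, define the magnetisation as the right derivative of the pressure in $h$. Define the critical point as the threshold for its positivity at $h=0$.

**Theorem 3.** Let $d\ge3$.

**(a)** For the $|\varphi|^4$ model on $\mathbb Z^d$ with $n\in\{1,2\}$ and any $\lambda>0$, the critical magnetisation is $O(h^\theta)$ as $h\downarrow0$.

**(b)** The spontaneous magnetisation of the nearest-neighbour XY model on $\mathbb Z^d$ vanishes at $\beta_c$.

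The exponent $\theta$ is very small. I do not prove rotation invariance of $\nu_\mu$, classify the states below $\mu_c$, or prove sharpness for $n=2$.

**Idea of the proof.** The magnetisation is a sum over weighted random walks, and switching off the field increases the weight of every walk. The zero-field weights sum to $g$, so the gain cannot be exponential in the length of a typical walk. If $M$ is not small and $b$ is small, however, the two measures differ locally along the walk. This forces an exponential gain, a contradiction. The divergent counterterm cancels in the ratio of the two weights.

## 2. Results used

**(C1) Griffiths and Ginibre inequalities** [Gi]. Take $n\le2$, ferromagnetic couplings, nonnegative fields, and $O(n)$-invariant single-site measures, which may depend on the site. Then the variables $\varphi^1_x$ and $\varphi_x\cdot\varphi_y$ have nonnegative means and covariances. For $n=1$ this holds for all monomials.

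**(C2) Infrared bound** [FSS]. For $p\ne0$, $\hat g(p)\le C_d|p|^{-2}$. This includes spins of fixed length.

**(C3)** Let $n=1$. In nonnegative fields, $\langle\varphi_x;\varphi_y;\varphi_z\rangle\le0$ (the GHS inequality). At $h=0$ the fourth cumulant satisfies the tree and Lebowitz bounds [SG, BFSo]:
$$-6\lambda\int\prod_{i=1}^4g(x_i-y)\,dy\le u_4(x_1,\dots,x_4)\le0 .$$

**(C4)** [ABF]. Consider a translation-invariant Ising ferromagnet on a finite periodic cube, with weight $\exp(\beta\sum J\sigma\sigma+H\sum\sigma)$ and $H>0$. Its magnetisation satisfies $m\le H\partial_Hm+m^3+\beta m^2\partial_\beta m$.

Only Theorem 1 uses the following three facts about Φ⁴₃.

**(F1)** For fixed $L$ and $\mu$, the measures $\nu_{\varepsilon,L,\mu}$ converge weakly as $\varepsilon\to0$, and $\sup_\varepsilon\chi<\infty$. See [HS, Theorem 2.2], [GH] and [BD, §1].

**(F2)** Let $C_m=(m^2-\Delta)^{-1}$ on $\mathbb T$ and $r=m^2-3\lambda C_m(0)+6\lambda^2\int C_m^3$. For all large $m$, $\|g-C_m\|_1+\|g-C_m\|_\infty\le c_\lambda$, uniformly in $m,\varepsilon,L$. See [BFSo], and [BD, §3] for tori.

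**(F3)** For sufficiently negative $\mu$, $\lim_{\varepsilon\to0}\chi$ is unbounded in $L$ [FSS, CGW].

## 3. Random walks

Sections 3 and 4 prove Theorem 2. There, $\lesssim$ hides constants depending only on $d,\lambda,A,\alpha,K$. The function $M$ is continuous and increasing in $h$ and vanishes at $h=0$. By lowering $h$ we may therefore assume $0<M\le1$. We may also assume
$$\eta:=h/M\le1,\qquad b\le1,$$
since otherwise the theorem is trivial.

### The representation

We use the representation of Brydges, Fröhlich and Spencer [BFSp]. For $t:\mathbb T\to[0,\infty)$, replace $|\varphi_x|^2$ by $|\varphi_x|^2+2t_x$ in the two potential terms of (1). Let $\langle\cdot\rangle_t$ be the resulting expectation and $Z(t)$ its partition function. Set
$$W(t)=\frac{Z(t)}{Z(0)},\qquad W(t'|t)=\frac{W(t+t')}{W(t)},$$
$$M_t(x)=\langle\varphi^1_x\rangle_t,\qquad S_t(x,y)=\langle\varphi_x\cdot\varphi_y\rangle_t .$$
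A superscript $0$ means $h=0$. The effect of $t$ is to add $2\lambda t_x$ to $r$ at $x$. By (C1), $M_t$ and $S_t$ therefore decrease in $t$ and increase in $h$.

With $\partial_x=\varepsilon^{-d}\partial/\partial t_x$,
$$-\partial_x\log W(t)=r+2\lambda t_x+\lambda S_t(x,x).\tag2$$
Define $D_t=S_t-S_t^0\ge0$ and $\Phi(t)=\log(W^0(t)/W(t))$. Then
$$\Phi'_t(x):=\partial_x\Phi(t)=\lambda D_t(x,x)\ge0.\tag3$$

Let $X$ be the walk with generator $\Delta$, and write
$$\sum_{\gamma:x}F(\gamma)=\int_0^\infty E_xF(X|_{[0,\tau]})\,d\tau .$$
A path $\gamma$ has duration $|\gamma|$ and endpoint $\gamma_+$. The symbol $\sum_{\gamma:x\to y}$ includes a factor $\delta(\gamma_+-y)$. When a path appears in place of $t$, it stands for its local time $\int_0^{|\gamma|}\delta(\gamma_\tau-\cdot)\,d\tau$.

We use two rules repeatedly. By the Markov property, summing over a path with a marked time is the same as summing over its two pieces; we call this *cutting*. Also, $\sum_{\gamma:0}$ is invariant under reversing the path and translating its new starting point to $0$.

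For a polynomial $F$, let $F_{i,x}=\varepsilon^{-d}\partial F/\partial\varphi_x^i+h1_{i=1}F$. Integration by parts in $\varphi^i_x$ gives
$$(\Delta_x+\partial_x)\big[W(t)\langle\varphi_x^iF\rangle_t\big]=-W(t)\langle F_{i,x}\rangle_t .\tag4$$
The operator $\Delta_x+\partial_x$ generates the walk together with its local time. Moreover $W(\gamma)\le\exp(-\lambda|\gamma|^2L^{-d}+|r||\gamma|)$. So the boundary term in Dynkin's formula vanishes at infinite time, and
$$\langle\varphi_x^iF\rangle_t=\sum_{\gamma:x}W(\gamma|t)\,\langle F_{i,\gamma_+}\rangle_{t+\gamma}.\tag5$$
Taking $F=1$ in (5) and in (4) gives, for $s>0$,
$$M_t(x)=h\sum_{\gamma:x}W(\gamma|t),\qquad s\sum_{\gamma:x}e^{-s|\gamma|}W(\gamma|t)M_{t+\gamma}(\gamma_+)\le M_t(x).\tag6$$

**Lemma 4.** Put $\Pi_t(x,y)=h\sum_{\gamma:x}W(\gamma|t)M_{t+\gamma}(y)$. For all $t\ge0$,
$$W(\gamma|t)\le W^0(\gamma|t),\qquad\sum_{\gamma:x\to y}W^0(\gamma|t)=\tfrac1nS^0_t(x,y)\le g(y-x),\tag7$$
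$$\Pi_t(x,y)\ge M_t(x)M_t(y)-g(y-x),\tag8$$
$$M_t(x)M_t(y)-n\,g(y-x)\le D_t(x,y)\le M_t(x)M_t(y).\tag9$$

*Proof.* The first claim follows from (3). The second follows from (5) and monotonicity in $t$.

Let $G_t(x,y)=\sum_{\gamma:x\to y}W(\gamma|t)$, so that $0\le G_t\le S^0_t/n\le g$. By (5) and (C1),
$$G_t+\Pi_t=\langle\varphi^1_x\varphi^1_y\rangle_t\ge M_t(x)M_t(y),\qquad S_t=nG_t+\Pi_t .$$
These give (8) and the lower bound in (9). They also give $D_t\le\Pi_t$. Finally $\Pi_t\le M_t(x)M_t(y)$, because $M_{t+\gamma}\le M_t$. ∎

### Two-point estimates

**Lemma 5.** Let $0<s\le1$.

(i) If $0\le f\le g$ and $\int f\le1/s$, then $s\int fg\lesssim\sqrt s+b$.

(ii) There is an even function $g_s$ with $\|g_s\|_1+\|g*g_s\|_\infty\lesssim s^{-d}$ such that, for all $t$,
$$\sum_{\gamma:x\to y}e^{-s|\gamma|}W^0(\gamma|t)\le g_s(y-x).$$

*Proof.* For $0<u\le1$, split the Fourier series of $g$ into $p=0$, $0<|p|\le u$ and $|p|>u$. By (C2) and Parseval,
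$$g\le b+Cu+v_u,\qquad v_u\ge0,\quad\|v_u\|_2^2\le C/u.\tag{10}$$
Let $0\le f\le g$ and $B=\|g*f\|_\infty$. Then $\|f\|_2^2\le\int fg\le B$, so $B\le(b+Cu)\|f\|_1+C(B/u)^{1/2}$. Hence
$$\|g*f\|_\infty\lesssim(b+u)\|f\|_1+1/u.\tag{11}$$
Taking $u=\sqrt s$ proves (i).

By (2) and (C1), $e^{-A|\gamma|}W^0(\gamma|t)$ is at most the corresponding weight with $r+A$ in place of $r$. Its sum over $\gamma:x\to y$ is therefore at most $\bar g(y-x)$. By Hölder's inequality we may take $g_s=\min(g,\,g^{1-s/A}\bar g^{s/A})$. Distinguishing whether or not $\bar g\le ge^{-\alpha|x|}$, we get
$$g_s\le ge^{-\alpha s|x|/A}+\bar ge^{\alpha|x|}.$$
Now apply (10) and (11) with $u=1$. ∎

### One, two and three walks

Let $Q_k$ be the measure on $k$ paths from $0$ with weight $h^kW(t)$, where $t$ is their total local time. Let $m_k$ be its total mass. By (6),
$$m_1=M,\qquad m_{k+1}=Q_k[M_t(0)]\le Mm_k .$$
Let $\mathbb E$ be expectation for a path $\omega$ under the probability measure $Q_1/M$. Cutting and (6) give, for $F\ge0$,
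$$\mathbb E\int_0^{|\omega|}F(\omega|_{[0,\tau]})\,d\tau=\frac1M\sum_{\gamma:0}W(\gamma)M_\gamma(\gamma_+)F(\gamma)\le\sum_{\gamma:0}W(\gamma)F(\gamma).\tag{12}$$
In particular $\mathbb E|\omega|\le1/\eta$.

Under $Q_2$, the two paths $\omega,\omega'$ glue into one path with a marked time. Marking a second time and exchanging the two marks gives the identities
$$Q_2\Big[\int_0^{|\omega|}se^{-s\tau}M_t(\omega_\tau)\,d\tau\Big]=Q_2\big[M_t(0)(1-e^{-s|\omega'|})\big],\tag{13}$$
$$Q_2\Big[\int g_s\,t\,M_t\Big]=Q_2\Big[M_t(0)\int g_s\,t\Big].\tag{14}$$

## 4. Proof of Theorem 2

We bound $m_3$ from above and from below.

### Upper bound

**Proposition 6.** $m_3\lesssim b+\eta^{1/(16d)}$.

*Proof.* **Step 1: the gain from removing the field is small.** By the definition of $\Phi$ and Lemma 5(ii),
$$\mathbb E\,e^{\Phi(\omega)-\eta|\omega|}=\eta\sum_{\gamma:0}W^0(\gamma)e^{-\eta|\gamma|}\lesssim\eta^{1-d}.$$
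Jensen's inequality and $\mathbb E|\omega|\le1/\eta$ give $\mathbb E\Phi(\omega)\lesssim1+\log(1/\eta)$.

On the other hand, $\Phi(\omega)=\int_0^{|\omega|}\Phi'_{\omega|_{[0,\tau]}}(\omega_\tau)\,d\tau$. Apply the equality in (12) and reverse the path. This gives
$$\mathbb E[M_\omega(0)\Phi'_\omega(0)]=h\,\mathbb E\Phi(\omega)\lesssim\sqrt\eta,\tag{15}$$
where we used $h\le\eta$.

**Step 2: moving one argument of $D$ along the walk.** By (4),
$$(\Delta_x+\partial_x)[WS_t(x,0)]=-W\,\big(n\delta(x)+hM_t(0)\big),$$
$$(\Delta_x+\partial_x)[W^0S^0_t(x,0)]=-W^0\,n\delta(x).$$
Since $WS^0=e^{-\Phi}W^0S^0$, the delta functions cancel in the difference:
$$(\Delta_x+\partial_x)[WD_t(x,0)]\le W\,\Phi'_t(x)\,S_t^0(x,0).$$
Dynkin's formula at an independent exponential time of rate $s\in(0,1]$ yields
$$s\sum_{\gamma:0}e^{-s|\gamma|}W(t+\gamma)D_{t+\gamma}(\gamma_+,0)\le W(t)D_t(0,0)+\sum_{\gamma:0}e^{-s|\gamma|}W(t+\gamma)\Phi'_{t+\gamma}(\gamma_+)S^0_{t+\gamma}(\gamma_+,0).$$
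Take $t=\omega'$ and apply $\eta\sum_{\omega':0}$. Glue the reversal of $\gamma$ to $\omega'$, and translate the resulting path to start at $0$. We obtain
$$\mathbb E\int_0^{|\omega|}se^{-s\tau}D_\omega(0,\omega_\tau)\,d\tau\le\mathcal E,\tag{16}$$
where
$$\mathcal E=\mathbb ED_\omega(0,0)+\mathbb E\Big[\Phi'_\omega(0)\int_0^{|\omega|}e^{-s\tau}S^0_\omega(0,\omega_\tau)\,d\tau\Big].$$

Put $Y=\int_0^{|\omega|}e^{-s\tau}g(\omega_\tau)\,d\tau$. By (12) and (7), the function $f(y)=\mathbb E\int_0^{|\omega|}e^{-s\tau}\delta(\omega_\tau-y)\,d\tau$ satisfies the hypotheses of Lemma 5(i). Therefore $s\mathbb EY\lesssim\sqrt s+b$. Cutting at two times gives
$$\mathbb EY^2\le2\iint g_s(y)g(y)\,g_s(z-y)g(z)\,dy\,dz\lesssim s^{-2d}.$$
By (9), $D_\omega(0,0)\le M_\omega(0)^2\le M_\omega(0)$. So (3) and (15) imply $\mathbb ED_\omega(0,0)^2\lesssim\sqrt\eta$. By Cauchy–Schwarz,
$$\mathcal E\le\mathbb E[D_\omega(0,0)(1+n\lambda Y)]\lesssim\eta^{1/4}s^{-d}.\tag{17}$$

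**Step 3: the left side of (16) controls $m_3$.** By (6), monotonicity in $t$, and (13),
$$\begin{aligned}M\,\mathbb E\int_0^{|\omega|}se^{-s\tau}M_\omega(0)M_\omega(\omega_\tau)\,d\tau&=Q_2\Big[\int_0^{|\omega|}se^{-s\tau}M_\omega(\omega_\tau)\,d\tau\Big]\\&\ge Q_2\big[M_t(0)(1-e^{-s|\omega'|})\big]\\&\ge m_3-\mathbb Ee^{-s|\omega|}.\end{aligned}$$
Also $\mathbb Ee^{-s|\omega|}\le\eta\|g_s\|_1$. Combine this with the lower bound in (9), with (16) and with (17):
$$m_3\le\eta\|g_s\|_1+ns\mathbb EY+\mathcal E\lesssim\sqrt s+b+\eta^{1/4}s^{-d}.$$
Choose $s=\eta^{1/(8d)}$. ∎

### Lower bound

We must show that three walks can leave the same point at a cost that is uniform in $\varepsilon$. Write $\langle t,\gamma\rangle=\int_0^{|\gamma|}t(\gamma_\tau)\,d\tau$. Integrating (2) along $\gamma$ and using monotonicity of $S_t$ gives
$$W(\gamma|t)\ge W(\gamma)e^{-2\lambda\langle t,\gamma\rangle}.\tag{18}$$
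Next, (5), (7) and monotonicity give
$$\langle\varphi_y^1|\varphi_x|^2\rangle_t\le2g(y-x)M_t(x)+M_t(y)S_t(x,x).$$
Equivalently,
$$-\partial_xM_t(y)\le2\lambda\,g(y-x)M_t(x).\tag{19}$$

The next lemma is a weak Harnack inequality. Its proof uses a last-intersection decomposition, a device familiar from self-avoiding walks [BFF].

**Lemma 7.** Let $0<s\le1$ and $p(y)=\sum_{\gamma:0\to y}e^{-s|\gamma|}W(\gamma)$. For every $t\ge0$,
$$s\int p\,M_t\lesssim s^{-d}\Big(M_t(0)+\int g_s\,t\,M_t\Big).$$

*Proof.* Define
$$R(x)=\sum_{\gamma:x}W(\gamma)e^{-s|\gamma|-2\lambda\langle t,\gamma\rangle}M_t(\gamma_+).$$
Integrating (19) along $\gamma$ gives
$$M_t(\gamma_+)\le M_{t+\gamma}(\gamma_+)+2\lambda\int_0^{|\gamma|}g(\gamma_+-\gamma_\tau)\,M_{t+\gamma|_{[0,\tau]}}(\gamma_\tau)\,d\tau .$$
Insert this into $R$. In the second term, cut $\gamma$ at $\tau$ into $\gamma'$ and $\gamma''$, and write $W(\gamma)=W(\gamma')W(\gamma''|\gamma')$. Drop the factor $e^{-2\lambda\langle t,\gamma''\rangle}$. The sum over $\gamma''$ is then at most $\int gg_s$. By (18) and (6),
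$$R(x)\le\Big(1+2\lambda\int gg_s\Big)\sum_{\gamma:x}e^{-s|\gamma|}W(\gamma|t)M_{t+\gamma}(\gamma_+)\lesssim s^{-d-1}M_t(x).$$

Now insert the identity
$$1=e^{-2\lambda\langle t,\gamma\rangle}+2\lambda\int_0^{|\gamma|}t(\gamma_\tau)\,e^{-2\lambda\langle t,\gamma|_{[\tau,|\gamma|]}\rangle}\,d\tau$$
into $\int pM_t=\sum_{\gamma:0}e^{-s|\gamma|}W(\gamma)M_t(\gamma_+)$. Cut at $\tau$ again. This time write $W(\gamma)=W(\gamma'')W(\gamma'|\gamma'')$ and sum over $\gamma'$ first, using (7) and Lemma 5(ii). The result is
$$\int pM_t\le R(0)+2\lambda\int g_s\,t\,R .$$
Together with the bound on $R$, this proves the lemma. ∎

**Proposition 8.** There are $c>0$ and $\kappa=\kappa(d)$ such that $\eta+b\le cM^{6+16d}$ implies $m_3\gtrsim M^\kappa$.

*Proof.* By (8), $Q_1[M_\omega(y)]=\Pi_0(0,y)\ge M^2-g(y)$. Equivalently, $Q_1[M-M_\omega(y)]\le g(y)$. Using (8) again,
$$Q_2[M_t(y)]=Q_1[\Pi_\omega(0,y)]\ge Q_1[M_\omega(0)M_\omega(y)]-g(y)\ge Mm_2-2g(y).$$
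Thus $Q_k[M_t(y)]\ge Mm_k-2g(y)$ for $k=1,2$.

Let $\eta+b\le s\le1$. By (12),
$$1=\mathbb Ee^{-s|\omega|}+\mathbb E\int_0^{|\omega|}se^{-s\tau}d\tau\le(\eta+s)\int p\le2s\int p .$$
Hence $f=p/(2s\int p)$ satisfies $f\le p\le g$ and $\int f=1/(2s)$. Replace $p$ by $f$ in Lemma 7, integrate against $Q_k$, and apply Lemma 5(i):
$$Mm_k-C\sqrt s\lesssim s^{-d}\Big(m_{k+1}+Q_k\Big[\int g_s\,t\,M_t\Big]\Big).\tag{20}$$

For $k=1$, the last term is $Q_1[\int g_s(\omega_\tau)M_\omega(\omega_\tau)\,d\tau]$. Cut $\omega$ at $\tau$ into $\gamma',\gamma''$ and use $M_\omega\le M_{\gamma''}$. Summing over $\gamma'$ by (7) bounds this term by $m_2\int gg_s$. So
$$M^2-C\sqrt s\lesssim s^{-2d}m_2.$$
Taking $s$ to be a small multiple of $M^4$ gives $m_2\gtrsim M^{2+8d}$.

For $k=2$, each marginal of $Q_2$ is at most $Q_1$. Cutting at two times gives
$$Q_2\Big[\Big(\int g_st\Big)^2\Big]\lesssim\iint g(y)g_s(y)\,g(z-y)g_s(z)\,dy\,dz\lesssim s^{-2d}.$$
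Also $Q_2[M_t(0)^2]\le m_3\le1$. By (14) and Cauchy–Schwarz, (20) becomes
$$Mm_2-C\sqrt s\lesssim s^{-2d}\sqrt{m_3}.$$
Take $s$ to be a small multiple of $M^{6+16d}$. Both choices of $s$ are allowed when $c$ is small. ∎

**Proof of Theorem 2.** Either $\eta+b>cM^{6+16d}$, or Propositions 6 and 8 give $M^\kappa\lesssim(\eta+b)^{1/(16d)}$. In both cases
$$M^{\kappa'}\lesssim\eta+b\le(h+b)/M$$
for some $\kappa'=\kappa'(d)$. ∎

We record a simple converse. Let $\bar\varphi=L^{-d}\int\varphi^1$. Since $M$ increases in $h$, $\langle e^{hL^d\bar\varphi}\rangle^0\le e^{hL^dM}$. Chebyshev's inequality and symmetry then give
$$b=\langle\bar\varphi^2\rangle^0\le2M^2+C(hL^d)^{-2}.\tag{21}$$

## 5. Proof of Theorem 3

Let $P$ denote the infinite-volume pressure. It is continuous in the parameters and convex in $h$. The critical points are nontrivial by [FSS] and the usual high-temperature bounds.

**(a)** For $r>r_c$, (21) shows that $b\to0$ as $L\to\infty$. Take $A=1+|r_c|$. By (2) and (7), $\bar g\le(1-\Delta)^{-1}$, so Theorem 2 applies uniformly in $r>r_c$. Hence $P(r,h)-P(r,0)\le Ch^{1+\theta}$ for small $h$. Let $r\downarrow r_c$ and use convexity in $h$.

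**(b)** Write the XY model with $n=2$, $\varepsilon=1$, $|\varphi_x|^2=\beta$ and weight $\exp(\sum_{x\sim y}\varphi_x\cdot\varphi_y+h\sum\varphi^1_x)$, where the first sum is over edges. Constants below are uniform for $\beta\in[\beta_c/2,\beta_c]$. As before, assume $M,\eta,b\le1$.

*Proposition 6 still holds.* Let $\rho_x=\beta-2t_x$. If every $\rho_x$ is positive, let $\langle\cdot\rangle_t$ be the same model with $|\varphi_x|^2=\rho_x$. Let $Z(t)$ be its partition function with respect to uniform angles, and set $W(t)=e^{2d\sum t}Z(t)/Z(0)$. Otherwise set $W(t)=0$.

For smooth $F$ on $\mathbb R^2$, the divergence theorem on a disc gives
$$2\partial_\rho\oint\varphi^iF=\oint\partial_iF,$$
where $\oint$ is the average over $|\varphi|^2=\rho$. This proves (4). The functions $W\langle\varphi^i_xF\rangle_t$ and $WD_t(x,0)$ tend to $0$ as $\rho_x\downarrow0$, so Dynkin's formula applies to them. Monotonicity in $t$ and $h$ follows from (C1), because the couplings, fields and spin lengths all increase with $\rho$.

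Equations (2) and (3) become
$$-\partial_x\log W=-2d+\frac1{\rho_x}\Big(\sum_{y\sim x}S_t(x,y)+hM_t(x)\Big),$$
$$\Phi'_t(x)=\frac1{\rho_x}\Big(\sum_{y\sim x}D_t(x,y)+hM_t(x)\Big)\ge0 .$$
So Lemma 4 holds. The first formula gives $W^0(\gamma|t)\le e^{2d|\gamma|}$. Hence Lemma 5 holds with $A=2d+1$ and $(1-\Delta)^{-1}$ in place of $\bar g$.

In Proposition 6, only (17) used the quartic potential. Here $D_t(0,0)=0$ and $S_t^0(0,y)\le\sqrt{\beta\rho_0}$. By (9), $\rho_0\Phi'_t(0)\le(2d+1)M_t(0)$. Therefore (15) gives
$$\mathcal E\lesssim s^{-1}\big(\mathbb E[\rho_0\Phi'_\omega(0)^2]\big)^{1/2}\lesssim s^{-1}\eta^{1/4},$$
which implies (17).

*A lower bound on $m_3$.* Put $z_x=\varphi_x^1+i\varphi_x^2=\sqrt\beta e^{i\psi_x}$. The operator $\partial_1+i\partial_2$ annihilates polynomials in $z$. So (5) gives $\langle z_0z_yz_w\rangle=Q_1[\Pi_\omega(y,w)]$, and in particular $m_3=\langle z_0^3\rangle$. Using (8) and $(M-M_\omega(y))(M-M_\omega(w))\ge0$, we obtain
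$$\langle z_0z_yz_w\rangle\ge M^3-g(y)-g(w)-g(y-w).$$
Fix $m\in(0,1]$ and suppose $M=m$. Apply (10) with $u$ a small multiple of $m^3$, and average $y,w$ over a large box of side $R=R(m)$ around $0$. If $b$ is small and $L$ is large in terms of $m$, we find $y,w$ in this box with $\langle z_0z_yz_w\rangle\ge m^3/2$.

For $a\in\mathbb Z^{\mathbb T}$ let $q(a)=\langle e^{ia\cdot\psi}\rangle\in[0,1]$. For neighbours $x,x'$ let $e=1_x-1_{x'}$. Regard the coefficient $J=\beta/2$ of $e^{i(\psi_x-\psi_{x'})}$ in the exponent of the weight as a variable. The unnormalised $q(a)$ is a power series in $J$ with nonnegative coefficients, and differentiating in $J$ replaces $a$ by $a+e$. Cauchy–Schwarz for this series gives
$$J^2q(a+e)^2\le q(a)\big(Jq(a+e)+J^2q(a+2e)\big)\le(J+J^2)\,q(a).$$
Moving $y$ and $w$ to $0$ in at most $2dR$ such steps shows that $m_3\ge c(m)>0$.

*Conclusion.* Let $\beta\in[\beta_c/2,\beta_c)$, so that $b\to0$ by (21). Suppose $\limsup_LM(\beta,h)>m$ with $h\le m$. Along a subsequence, lower the field until $M=m$. Proposition 6 then gives $c(m)\lesssim(h/m)^{1/(16d)}$. This is false for $h$ below some $h_0(m)>0$ independent of $\beta$.

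Thus $P(\beta,h)-P(\beta,0)\le mh$ for $h<h_0(m)$. Let $\beta\uparrow\beta_c$, then $h\downarrow0$, then $m\downarrow0$. ∎

## 6. Removing the cutoffs

From now on we consider Φ⁴₃. We first verify the hypothesis of Theorem 2, following the method of [BFSo].

**Lemma 9.** There is $\mu_0$ such that $\int e^{|x|}g\le6$ for all $\mu\ge\mu_0$ and all $\varepsilon,L$.

*Proof.* Take $r$ as in (F2). Put $J=6\lambda^2g^3$ and $k=r+3\lambda g(0)-\int J$. Integration by parts gives $(-\Delta+r)g(x)+\lambda\langle\varphi_x^3\varphi_0\rangle=\delta(x)$. With the tree bound this yields
$$\Big(-\Delta+k+\int J\Big)g-J*g\le\delta .$$
By (F2), $k\ge m^2-C_\lambda$ and $g^3\le8C_m^3+4c_\lambda^2g$.

For $0\le\alpha\le1$ let $w(x)=\cosh(\alpha x_1)$, where $|x_1|\le L/2$, and let $I(\alpha)=\int wg$. We have $w(x+y)+w(x-y)\le2w(x)w(y)$. Also $\int C_m^3(w-1)$ is bounded uniformly for $m\ge2$. Testing the inequality above against $w$ therefore gives
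$$\big(m^2-C_\lambda-C_\lambda I(\alpha)\big)I(\alpha)\le1,\qquad I(0)\le1/k .$$
For a large fixed $m$, this gives $I(0)<1$ and excludes $I(\alpha)=1$. By continuity $I(1)<1$, and so $\int e^{|x|}g\le6$.

Finally, $r-a_\varepsilon$ is bounded uniformly in $\varepsilon$ and $L$. Let $\mu_0$ be its supremum and use (C1). ∎

For $f\ge0$ let $\Psi(f)=\log\langle e^{\varphi(f)}\rangle$ at $h=0$. By GHS, covariances decrease when a nonnegative field is added. Hence, for $f,f'\ge0$,
$$\Psi(f)\le\tfrac12\int f\,(g*f),\qquad0\le\Psi(f+f')-\Psi(f)-\Psi(f')\le\int f\,(g*f').\tag{22}$$
The first bound gives uniform integrability. By (F1), $\chi$ and $\Psi(f)$ therefore converge as $\varepsilon\to0$ at fixed $L$.

Now allow rectangular tori with dyadic sides, and let $\mathbb T'$ be obtained from $\mathbb T$ by doubling one side. View $\mathbb T'$ as two copies of $\mathbb T$, called sheets, with the edges across one seam reconnected crosswise. Place the seam opposite the origin. For $x$ in the first sheet, let $x'$ be its copy in the second. For $f$ on $\mathbb T$, let $f_1,f_2$ be its copies on the two sheets.

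**Lemma 10.** For $f\ge0$,
$$|g_{\mathbb T}(x)-g_{\mathbb T'}(x)|\le g_{\mathbb T'}(x'),\qquad\Psi_{\mathbb T'}(f_1-f_2)\le2\Psi_{\mathbb T}(f)\le\Psi_{\mathbb T'}(f_1+f_2).$$

A related upper bound for the Ising two-point function appears in [LPS]. The proof below uses the four-copy method of Ellis and Monroe [EM].

*Proof.* Given fields $\varphi,\varphi'$ on the two sheets, set $u,v=(\varphi\pm\varphi')/\sqrt2$. Let $(u,v)$ come from two independent copies of $\mathbb T$. Let $(\tilde u,\tilde v)$ come from an independent field on $\mathbb T'$. A seam edge carries the coupling $u_xu_y+v_xv_y$ in the first system and $\tilde u_x\tilde u_y-\tilde v_x\tilde v_y$ in the second. Set
$$\xi^1,\xi^2=(\tilde u\pm u)/\sqrt2,\qquad\xi^3,\xi^4=(v\pm\tilde v)/\sqrt2 .$$
The total coupling is $\sum_i\xi^i_x\xi^i_y$ on an ordinary edge. On a seam edge it is
$$\xi^1_x\xi^1_y+\xi^2_x\xi^2_y+\xi^3_x\xi^4_y+\xi^4_x\xi^3_y.$$
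At each site, the sum of the four fourth powers equals $-6\xi^1\xi^2\xi^3\xi^4$ plus a polynomial that is even in each $\xi^i$.

Expanding the exponential of the couplings and of this product term shows that every monomial in $\xi$ has nonnegative expectation. Each of
$$\tilde u_0\tilde u_x-u_0u_x,\qquad v_0v_x-\tilde v_0\tilde v_x,\qquad e^{\sqrt2\tilde u(f)}-e^{\sqrt2u(f)},\qquad e^{\sqrt2v(f)}-e^{\sqrt2\tilde v(f)}$$
is a series in $\xi$ with nonnegative coefficients. Taking expectations gives the four inequalities. ∎

Let $X_{\mathbb T}(\alpha,\mu)=\int e^{\alpha|x|}g$. By Lemma 10 it increases when a side is doubled. In particular $\chi_{\varepsilon,L}$ increases to a limit $\chi_\varepsilon$ as $L\to\infty$. By (C1) and the Lebowitz bound, $0\le-\partial_\mu g\le g*g$. Consequently
$$\mu\mapsto1/X_{\mathbb T}(\alpha,\mu)\text{ is increasing and 1-Lipschitz for each }\alpha\ge0.\tag{23}$$

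**Lemma 11.** Fix $K\ge6$ and $\mu_1\in\mathbb R$. There is $\alpha>0$ with the following property. If $\mu\ge\mu_1$ and $\chi_\varepsilon(\mu)\le K$, then $X_{\mathbb T}(\alpha,\mu)\le4K$ for every $\mathbb T$. Moreover $\chi_{\varepsilon,L}(\mu)$, and $\Psi_{\varepsilon,L}(f)$ for $0\le f\in C_c^\infty$, converge as $L\to\infty$ uniformly over such $(\varepsilon,\mu)$.

*Proof.* Suppose $X(\alpha,\mu')\le4K$ for some $\mu'\ge\mu$. Cauchy–Schwarz gives $X(\alpha/2,\mu')\le2K$. Then (23) gives
$$X\big(\alpha/2,\ \mu'-\tfrac1{4K}\big)\le4K.$$
Start from Lemma 9 and iterate a bounded number of times. This proves the first claim.

Now double a side of length at least $L$. By Lemma 10,
$$0\le\chi_{\mathbb T'}-\chi_{\mathbb T}\le2\int_{\text{second sheet}}g_{\mathbb T'}\le8Ke^{-\alpha L/2}.$$
For large $L$, we also have $\zeta:=\int f_1(g_{\mathbb T'}*f_2)\le C_fe^{-\alpha L/2}$. Write $\Psi'=\Psi_{\mathbb T'}(f_1)$. By (22), $\Psi_{\mathbb T'}(f_1+f_2)\le2\Psi'+\zeta$. By symmetry and (C1),
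$$\langle e^{\varphi(f_1-f_2)}\rangle=2\langle\cosh\varphi(f_1)\cosh\varphi(f_2)\rangle-\langle e^{\varphi(f_1+f_2)}\rangle\ge e^{2\Psi'}(2-e^\zeta).$$
Lemma 10 now gives $|\Psi_{\mathbb T}(f)-\Psi'|=O(\zeta)$. These errors are summable over successive doublings. ∎

## 7. Proof of Theorem 1

### The critical point and part (a)

Fix $\mu$ and $K\ge6$. We claim that $\min(\chi_{\varepsilon,L},K)\to\min(\chi_\varepsilon,K)$ as $L\to\infty$, uniformly in $\varepsilon$. If $\chi_\varepsilon(\mu)\le K$, this is Lemma 11. Otherwise, (23) and Lemma 9 provide $\mu'>\mu$ with $\chi_\varepsilon(\mu')=K$. Then $\chi_{\varepsilon,L}(\mu)\ge\chi_{\varepsilon,L}(\mu')\ge K-o(1)$, again uniformly.

Since $\chi_{\varepsilon,L}$ also converges at fixed $L$, the joint limit $\chi(\mu)\in[0,\infty]$ exists and equals $\lim_{\varepsilon\to0}\chi_\varepsilon(\mu)$. By (23), $1/\chi(\mu)$ is increasing and 1-Lipschitz. It vanishes for very negative $\mu$ by (F3), and it is positive at $\mu_0$. Define
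$$\mu_c=\max\{\mu:\chi(\mu)=\infty\}.$$
Then $\chi(\mu)\ge(\mu-\mu_c)^{-1}$ for $\mu>\mu_c$.

Let $\mu>\mu_c$. Lemma 11 applies for small $\varepsilon$, so $\Psi(f)$ has a joint limit for every $0\le f\in C_c^\infty$. The covariance bound (10) gives tightness in $\mathcal S'$. By (22), any limit point has these Laplace transforms, and they determine it. Hence the measures converge.

By (22) and Lemma 11, the covariance of $e^{\varphi(f)}$ and $e^{\varphi(f'(\cdot-x))}$ is $O(e^{-\alpha|x|})$ for all nonnegative $f,f'\in C_c^\infty$, with $\alpha$ depending only on $\lambda$ and $\mu$. This is the asserted decay. The uniform exponential moment also shows that the two-point function of $\nu_\mu$ has integral $\chi(\mu)$. Finally, $M\le\chi h$ by GHS.

### Lower bounds in (c)

We first put (C4) into a form that does not involve $\varepsilon$:
$$M\le h\,\partial_hM-3\lambda M^2\partial_\mu M.\tag{24}$$
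Fix $\varepsilon$ and $L$. Following [SG], place $N=(L/\varepsilon)^j$ Ising spins at each site. Let $\bar\sigma_x$ be their average and put $\varphi_x=c_N\bar\sigma_x$, where $N=3\lambda\varepsilon^3c_N^4$. Use the weight
$$\exp\Big(\beta\Big[\tfrac N2\sum_x\bar\sigma_x^2-\tfrac12\int\big(|\nabla\varphi|^2+r\varphi^2\big)\Big]+h\int\varphi\Big).$$
For large $N$ this is a translation-invariant ferromagnet on a periodic cube of dimension $3+j$. At $\beta=1$, the law of $\varphi$ converges with all moments to (1) as $j\to\infty$ [SG].

Let $M_N=\langle\varphi_0\rangle$ in this system. Multiplying (C4) by $c_N$ gives
$$M_N\le h\partial_hM_N+c_N^{-2}\big(M_N^3+M_N^2\partial_\beta M_N\big).$$
Since $\frac N2\sum\bar\sigma_x^2=\frac32\lambda c_N^2\int\varphi^2$, we have $\partial_\beta M_N=-3\lambda c_N^2\,\partial_\mu M_N+O(1)$. Letting $N\to\infty$ proves (24).

We integrate (24) as in [ABF]. GHS gives $\langle\varphi_0;\varphi_y^2\rangle\le2M\langle\varphi_0;\varphi_y\rangle$, and hence
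$$-\partial_\mu M\le M\partial_hM.\tag{25}$$
By (24) and (25), $\partial_h(h/M)\le3\lambda M\partial_hM$. Therefore $h/M\le1/\chi+\frac32\lambda M^2$. Since $\chi(\mu_c)=\infty$,
$$\liminf M(\mu_c,h)\ge(2h/3\lambda)^{1/3}.\tag{26}$$
By monotonicity, the same bound holds for $\mu<\mu_c$.

Next divide (24) by $hM$ and integrate over $[\mu,\mu_c]\times[h_0,h]$. Monotonicity gives
$$(\mu_c-\mu)\log\frac h{h_0}\le(\mu_c-\mu)\log\frac{M(\mu,h)}{M(\mu_c,h_0)}+\frac{3\lambda}2M(\mu,h)^2\log\frac h{h_0}.$$
Pass to a sequence attaining $m=\liminf M(\mu,h)$, which we may assume finite, and use (26). Divide by $\log(1/h_0)$ and let $h_0\downarrow0$. The result is $\frac23(\mu_c-\mu)\le\frac32\lambda m^2$, as required.

### Upper bound in (c), and part (d)

By Lemma 9, Theorem 2 applies with constants that are uniform in $\varepsilon$, $L$, and $\mu$ bounded below. By (25),
$$\tfrac d{d\sigma}M(\mu+\sigma,h+\sigma)\ge(1-M)\,\partial_hM,$$
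so $\min(M,1)$ is nondecreasing along this line. If $\sigma>\mu_c-\mu$, then $b\to0$ at $\mu+\sigma$, by (a). Theorem 2 at that point gives
$$\limsup\min\big(M(\mu,h),1\big)\le C(h+\sigma)^\theta .$$
Let $\sigma\downarrow\mu_c-\mu$. This proves (c).

For $\mu<\mu_c$, the lower bound in (c) stays positive as $h\downarrow0$. Theorem 2 with a small fixed $h$ therefore forces $\liminf b>0$. In particular $\chi_\varepsilon(\mu)=\infty$ for small $\varepsilon$. For $\mu>\mu_c$ we have $\chi_\varepsilon(\mu)<\infty$ for small $\varepsilon$. This proves (d).

### Part (b)

By (c) and (21), $b\to0$ at $\mu_c$. So (10) gives tightness there. Fix $0\le f\in C_c^\infty$ and a small $h>0$. For small $\varepsilon$ and large $L$, we have $M\le1$ and $\|g*f\|_\infty\le C_f$, uniformly for $\mu\ge\mu_c$.

Let $\Psi_{\mu,h}(f)=\log\langle e^{\varphi(f)}\rangle_{\mu,h}$. If $M(x;k)$ denotes the magnetisation at $x$ in the field $k$, then
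$$\Psi_{\mu,h}(f)=\int_0^1\!\!\int f(x)M(x;h+af)\,dx\,da.$$
By GHS, $M(x;h+af)\le M(\mu,h)+M(x;af)$ and $M(x;af)\le g*f(x)$. Hence
$$0\le\Psi_{\mu,h}(f)-\Psi_{\mu,0}(f)\le M(\mu,h)\int f .$$
GHS also gives
$$-\partial_\mu M(x;h+af)\le\int\langle\varphi_x;\varphi_y\rangle_{\mu,h}\,M(y;h+af)\,dy\le C_f\,\partial_hM\le C_f/h .$$
Combining these estimates, for $\mu>\mu_c$,
$$0\le\Psi_{\mu_c,0}(f)-\Psi_{\mu,0}(f)\le C_f\Big(\frac{\mu-\mu_c}h+M(\mu_c,h)\Big).$$
Take the joint limit, then let $\mu\downarrow\mu_c$, then let $h\downarrow0$. By (a) and (c), $\Psi_{\mu_c,0}(f)$ converges. Thus $\nu_{\varepsilon,L,\mu_c}$ converges to $\lim_{\mu\downarrow\mu_c}\nu_\mu$.

By (C2) and $b\to0$, the covariance of $\nu_{\mu_c}$ has a spectral density bounded by $C|p|^{-2}$. The Riemann–Lebesgue lemma and (22) show that translates of the variables $e^{\varphi(f)}$ decorrelate. These variables span a dense subspace of $L^2$, so $\nu_{\mu_c}$ is mixing.

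Finally, the two-point function of $\nu_{\mu_c}$ dominates that of $\nu_\mu$ for every $\mu>\mu_c$. Its integral is therefore at least $\sup_{\mu>\mu_c}\chi(\mu)=\infty$. ∎
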